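# Eigenvalue multiplicities characterize the round sphere among analytic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yau asked whether a metric on $S^2$ whose Laplace eigenvalues have multiplicities $1,3,5,\dots$ must be round. We prove this for real-analytic metrics, in a stronger form: on a closed analytic surface the multiplicity of an eigenvalue $\lambda$ is $o(\sqrt\lambda)$, unless the curvature is constant and positive. We also answer the question for all smooth metrics near the round one, which settles Zelditch's deformation problem.

## 1. Introduction

Let $m(\lambda)$ be the multiplicity of an eigenvalue of the nonnegative Laplacian $\Delta$ on a closed connected surface, and let $K$ be the Gauss curvature. The Weyl law gives $m(\lambda)=O(\sqrt\lambda)$. A metric on $S^2$ is *maximally degenerate* if its distinct eigenvalues have multiplicities $1,3,5,\dots$. Yau's question [Y] is whether such a metric is round.

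**Previous results.** Engman [E] proved this for metrics of revolution. Zelditch [Z1] proved the analogue for $\mathbb{RP}^2$. He also showed that a maximally degenerate metric on $S^2$ is Zoll (all geodesics are closed) and that its *band invariant* $q$ vanishes. This is a function on the space of geodesics, recalled in Section 3. He gave curvature formulas for it in [Z1, Z2].

Zoll metrics form an infinite-dimensional family, and Zelditch [Z3] lists two further problems.

- Can $q$ vanish for a non-round Zoll metric?
- Can the round metric be deformed while keeping all its multiplicities?

Macià and Rivière [MR] showed that $q$ is nonconstant for Zoll metrics of revolution that satisfy a nondegeneracy condition at the equator. I know of no rigidity result for these questions without a symmetry assumption.

**New results.**

**Theorem 1.** *A closed connected real-analytic Riemannian surface satisfies*
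$$\limsup_{\lambda\to\infty} m(\lambda)/\sqrt\lambda>0$$
*if and only if it has constant positive curvature. In particular, every analytic maximally degenerate metric on $S^2$ is round.*

**Theorem 2.** *Let $g$ be a smooth Zoll metric on $S^2$ with geodesics of length $2\pi$. If $q$ is constant, then $K-1$ vanishes to infinite order along some closed geodesic. If $g$ is also analytic, it is therefore round.*

**Theorem 3.** *The round metric has a neighborhood in the $C^\infty$ topology in which every maximally degenerate metric has constant curvature.*

Yau's question for arbitrary smooth metrics is not fully resolved here. A counterexample would have to be a non-analytic Zoll metric outside this neighborhood, with curvature constant to infinite order along a closed geodesic.

**Method.** We start from the reduction used by Hall, Hitrik and Sjöstrand [HHS], which goes back to Weinstein [W]. Averaging along a periodic flow turns a perturbation into a function on the surface of closed orbits, and regular values of that function split the spectral clusters. The difficulty for Zoll metrics is to show that the function has any regular point.

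We write $q$ as a sum of two quadratic forms, each with two negative directions. If $q\equiv0$, the distance to the first conjugate point must then satisfy one of two winding conditions along each geodesic. An Euler characteristic count shows that this is impossible. Theorem 3 has an independent proof, which combines a Grushin reduction on each cluster with a trace identity.

## 2. The space of geodesics

In Sections 2–4, $g$ is a smooth Zoll metric on $S^2$. By Gromoll–Grove [GG], its geodesics are simple and have a common length, which we normalize to $2\pi$.

The unit tangent bundle $N\cong\mathbb{RP}^3$ has the standard frame $X,H,V$ (geodesic, horizontal, vertical) and dual coframe $\alpha,\eta,\psi$. They satisfy
$$d\alpha=\psi\wedge\eta,\qquad d\eta=\alpha\wedge\psi,\qquad d\psi=-K\alpha\wedge\eta .$$
Put $\kappa=HK$, the derivative of $K$ normal to the geodesic. Primes denote derivatives in arclength $t$.

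Let $\mathrm{pr}:N\to\Gamma$ be the quotient by the geodesic flow. The tangent space $T_\gamma\Gamma$ is the space of solutions of $J''+KJ=0$ along $\gamma$, all of which are periodic. The Wronskian is an area form $\omega$ on $\Gamma$, and $\mathrm{pr}^*\omega=-d\alpha$. Since $\Gamma$ is orientable with finite fundamental group, it is a sphere. The circle bundle $N\to\Gamma$ has Euler number $\pm2$, so $\int_\Gamma\omega=4\pi$.

Fix a metric on $\Gamma$ with area form $\omega$. For an oriented orthonormal basis $j_1,j_2$ of $T_\gamma\Gamma$, write $j_1+ij_2=Re^{is}$ with $R>0$. Then
$$s'=R^{-2},\qquad R''+KR=R^{-3}.\tag{1}$$
The map $\gamma'(t)\mapsto \cos s(t)\,j_1+\sin s(t)\,j_2$ does not depend on the basis. It is a covering from $N$ to the unit tangent bundle of $\Gamma$. Both spaces are $\mathbb{RP}^3$, so it is a diffeomorphism. We identify the two, so that $s\in\mathbb R/2\pi\mathbb Z$ is the angle on each fiber.

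The Jacobi field with $\zeta_t(t)=0$ and $\zeta_t'(t)=1$ is
$$\zeta_t(t_1)=R(t)R(t_1)\sin\big(s(t_1)-s(t)\big).\tag{2}$$

Let $\mathcal F$ be the space of smooth real functions $F=\sum F_ne^{ins}$ with $F_{\pm1}=F_{\pm3}=0$. Put
$$L=(\partial_s^2+1)(\partial_s^2+9),\qquad d_n=(n^2-1)(n^2-9),\qquad E_2[F]=2\pi\sum_{|n|\ne1,3}\frac{|F_n|^2}{d_n}.$$
Only the terms $n=\pm2$ are negative. Along a geodesic $\gamma$, define
$$F_\gamma=R^5\kappa,\qquad E_1(\gamma)=2\pi-\int_\gamma K\,dt,\qquad E_2(\gamma)=E_2[F_\gamma].$$

**Lemma 4.** *We have $F_\gamma\in\mathcal F$ and*
$$E_2(\gamma)=\frac16\int_0^{2\pi}\!\!\int_0^t\kappa(t)\kappa(t_1)\,\zeta_{t_1}(t)^3\,dt_1\,dt.\tag{3}$$
*Moreover $\int_\Gamma E_1\,\omega=\int_\Gamma E_2\,\omega=0$.*

The first assertion is the identity $\int_\gamma\kappa J^3=0$ of [Z1].

*Proof.* Pull back the Levi-Civita connection of $\Gamma$ to $N$. Let $\mathcal A$ be its $\mathfrak{sl}_2$-valued connection form in the frame $(\mathrm{pr}_*H,\mathrm{pr}_*V)$. Vanishing torsion gives $\mathcal A=-M\alpha+S_1\eta+S_2\psi$, where
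$$M=\begin{pmatrix}0&1\\-K&0\end{pmatrix},\quad S_1=\begin{pmatrix}a_1&a_2\\-a_0&-a_1\end{pmatrix},\quad S_2=\begin{pmatrix}a_2&a_3\\-a_1&-a_2\end{pmatrix}$$
for some $a_i\in C^\infty(N)$. The curvature $\Omega$ is pulled back from $\Gamma$, so $\Omega(X,\cdot)=0$. Thus
$$S_2'+S_1=[M,S_2],\qquad S_1'+HM-KS_2=[M,S_1].$$
In components,
$$a_3'=-3a_2,\quad a_2'=Ka_3-2a_1,\quad a_1'=2Ka_2-a_0,\quad a_0'=3Ka_1-\kappa .$$
Hence every Jacobi field satisfies
$$\big(a_0J^3+3a_1J^2J'+3a_2JJ'^2+a_3J'^3\big)'=-\kappa J^3 .$$
Integration over a period gives $F_\gamma\in\mathcal F$.

Now take $J=\zeta_t$ and integrate over $[0,t]$. This gives
$$\frac{a_3}{R^3}=c(s)+\int_{s(0)}^sF_\gamma(\sigma)\sin^3(s-\sigma)\,d\sigma,$$
where $c$ is a cubic form in $\cos s,\sin s$. Therefore $L(a_3/R^3)=6F_\gamma$ and $\int_\gamma\kappa a_3\,dt=6E_2(\gamma)$. Formula (3) follows.

Gauss–Bonnet gives $\int_NK=8\pi^2=\operatorname{vol}N$, so $E_1$ has mean zero.

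For $E_2$, we compute the Chern–Simons integral
$$\mathrm{CS}=\int_N\operatorname{tr}\big(\mathcal A\wedge\Omega-\tfrac13\mathcal A^3\big)$$
in two frames. Since $\Omega(H,V)=HS_2-VS_1+M+[S_1,S_2]$, the integrand evaluated on $(X,H,V)$ is $2K-\operatorname{tr}\big(M(HS_2-VS_1)\big)$. The fields $H,V$ preserve volume and $VM=0$. Integration by parts gives
$$\mathrm{CS}=\int_N(2K-\kappa a_3)=16\pi^2-6\int_\Gamma E_2\,\omega .$$

The second frame is $(j_1,j_2)$ rotated by the angle $s$. By (2), its second vector is $R^{-1}\mathrm{pr}_*V$. The change of frame is thus triangular with positive diagonal. It is null-homotopic and leaves $\mathrm{CS}$ unchanged. In this frame the connection form is $\left(\begin{smallmatrix}0&-\phi\\ \phi&0\end{smallmatrix}\right)$, with $\phi(\partial_s)=1$ and $d\phi=-K_\Gamma\,\omega$. So $\mathrm{CS}=-2\int_N\phi\wedge d\phi=16\pi^2$ by Gauss–Bonnet on $\Gamma$. ∎

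## 3. The band invariant

We use the averaging theorem of Weinstein [W] and Colin de Verdière [C]. It states that
$$\Delta=A^2-\tfrac14+Q,$$
where $A$ and $Q$ are commuting self-adjoint classical pseudodifferential operators of orders $1$ and $0$, and $\operatorname{spec}A\subset\mathbb N_0+\frac12$. The principal symbol of $Q$ descends to a function $q$ on $\Gamma$, the *band invariant*. Furthermore:

**(S)** The space $\ker(A-k-\frac12)$ has dimension $O(k)$. The normalized eigenvalue counting measure of $Q$ on it converges weakly to $q_*(\omega/4\pi)$ as $k\to\infty$.

Formulas of the following kind, and the use of Gaussian beams to obtain them, are due to Zelditch [Z1–Z3]. We give a derivation because the signs are essential.

**Proposition 5.** $q=(E_1+E_2)/8\pi$.

*Proof.* In Fermi coordinates along $\gamma$ we have $g=dy^2+j^2dt^2$, with
$$j^{-2}=1+K(t)y^2+\tfrac13\kappa(t)y^3+b(t)y^4+O(y^5).$$
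Writing $D=-i\partial$,
$$j^{1/2}\Delta j^{-1/2}=D_tj^{-2}D_t+D_y^2-\tfrac12K(t)+O(y).$$
Let $\nu=k+\frac12$ and $x=\sqrt\nu\,y$, and conjugate by $e^{i\nu t}$. On functions that are Schwartz in $x$, the operator becomes $\nu^2+\nu L_0+\nu^{1/2}L_1+L_2+O(\nu^{-1/2})$, where
$$L_0=2D_t+D_x^2+Kx^2,\qquad L_1=\tfrac13\kappa x^3,$$
$$L_2=(D_t+Kx^2)^2+(b-K^2)x^4-\tfrac12K .$$

Let $e_n$ be the normalized Hermite functions. By (1), the functions
$$\varphi_n=R^{-1/2}e^{iR'x^2/(2R)}\,e_n(x/R)\,e^{-i(n+1/2)s}$$
solve $L_0\varphi_n=0$. They are antiperiodic in $t$, as is $e^{i\nu t}$.

Write $F=F_\gamma$ and $x_d=\langle x^3e_n,e_{n+d}\rangle$, with $x_d=0$ if $n+d<0$. Since $F\in\mathcal F$, the equation $L_0\tilde\varphi=-L_1\varphi_n$ has the antiperiodic solution
$$\tilde\varphi=-\frac16\sum_{d=\pm1,\pm3}x_d\,\varphi_{n+d}\sum_{|l|\neq1,3}\frac{F_l\,e^{i(l+d)s}}{l+d}.$$
Cut off $e^{i\nu t}(\varphi_n+\nu^{-1/2}\tilde\varphi)$ in $y$ and normalize. This gives unit vectors $u_\nu$, microlocally concentrated on the orbit $\gamma$, with $\|(\Delta-\nu^2)u_\nu\|=O(1)$.

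It follows that $\|(A^2-\nu^2)u_\nu\|=O(1)$. So $u_\nu$ lies within $O(1/\nu)$ of $\ker(A-\nu)$, and $\langle(A^2-\nu^2)u_\nu,u_\nu\rangle\to0$. Therefore, for every $n$,
$$q(\gamma)-\frac14=\frac1{2\pi}\int_0^{2\pi}\langle L_1\tilde\varphi+L_2\varphi_n,\varphi_n\rangle_{L^2(dx)}\,dt.\tag{4}$$

Put $I_n=n^2+n+\frac12$ and $\sigma_d=\sum_{|l|\ne1,3}|F_l|^2/(l^2-d^2)$. The Hermite matrix elements satisfy
$$x_3^2-x_{-3}^2=\tfrac18\big(9I_n+\tfrac32\big),\qquad x_1^2-x_{-1}^2=\tfrac98\big(3I_n-\tfrac12\big).$$
So $L_1$ contributes to (4) the amount
$$\frac1{18}\sum_{d=1,3}d\,\sigma_d\,(x_d^2-x_{-d}^2)=\frac3{16}(\sigma_1+\sigma_3)I_n+\frac{\sigma_3-\sigma_1}{32}.$$
The last term equals $E_2/8\pi$.

For $L_2$, note that $(D_t+Kx^2)\varphi_n=\frac12(Kx^2-D_x^2)\varphi_n$. The Weyl symbol of $(Kx^2-D_x^2)^2$ is $(Kx^2-\xi^2)^2+K$. A homogeneous quartic Weyl symbol has expectation in $\varphi_n$ proportional to $I_n$. Indeed, $\varphi_n$ is a metaplectic image of $e_n$, quartics are spanned by fourth powers of linear forms, and $\langle x^4e_n,e_n\rangle=\frac32I_n$. So $L_2$ contributes a multiple of $I_n$ plus the mean of $K/4-K/2$.

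Thus (4) reads $q=(E_1+E_2)/8\pi+\beta I_n$, with $\beta$ independent of $n$. This holds for all $n$, so $\beta=0$. ∎

By Lemma 4, **if $q$ is constant then $E_1+E_2\equiv0$.**

## 4. The distance to the first conjugate point

For $v\in N$, let $\pi+r(v)$ be the first conjugate time along the geodesic with initial vector $v$. Write $R_+(s)=R(s+\pi)$. By (2), $t(s+\pi)=t(s)+\pi+r(s)$. Hence $r$ is smooth, and
$$|r|<\pi,\qquad r(s+\pi)=-r(s),\qquad r_s=R_+^2-R^2 .$$

Let $\mathcal H$ be a plane field on $N$ transverse to the fibers over $\Gamma$. The restriction $dr|_{\mathcal H}$ defines a horizontal gradient $G(v)\in T_{\mathrm{pr}(v)}\Gamma$. On each fiber we view $G$ as a complex function of $s$, using the basis $j_1,j_2$. Call a fiber

- **type I** if $P=r-ir_s$ is nowhere zero on it and has winding number $+1$;
- **type II** if $G$ is nowhere zero on it and has winding number $-1$.

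Both conditions are open. At a simple zero of $r$ we have $\partial_s\arg P=1$. So on a type I fiber, $r$ has exactly two zeros, both simple.

The next lemma uses a Wirtinger argument in the spirit of Green [Gr].

**Lemma 6.** *If $E_1(\gamma)\le0$ and $K\not\equiv1$ on $\gamma$, then $\gamma$ has type I.*

*Proof.* Put $u=e^{it}/R$, with Fourier coefficients $u_n$ in $s$. By (1) and integration by parts,
$$E_1=\int_0^{2\pi}\big(|u_s|^2-|u|^2\big)\,ds=2\pi\sum(n^2-1)|u_n|^2 .$$
Let $u^e$ be the $\pi$-periodic part of $u$. Odd modes contribute nonnegatively, so this form is nonpositive on $u^e$. If $u^e=0$, then $u$ has only the modes $\pm1$. In that case $e^{it}=Ru$ is a Jacobi field and $K\equiv1$. Hence $u^e\ne0$, which forces $u_0\ne0$.

For $0\le\theta\le1$, the function $u_0+\theta(u^e-u_0)$ is nonzero, smooth and $\pi$-periodic, and the form is nonpositive on it. If it vanished at some $s_0$, Wirtinger's inequality on $[s_0,s_0+\pi]$ would make it a nonzero multiple of $|\sin(s-s_0)|$. This contradicts smoothness. So $u^e$ has no zeros and has winding number $0$.

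Finally,
$$2e^{-it-ir/2}u^e=\Big(\frac1R-\frac1{R_+}\Big)\cos\frac r2-i\Big(\frac1R+\frac1{R_+}\Big)\sin\frac r2 .$$
The left side has winding number $-1$. The real and imaginary parts on the right have the signs of $r_s$ and $-r$. Thus $r_s-ir$ has winding number $-1$, and $P=-i\,\overline{(r_s-ir)}$ has winding number $+1$. ∎

Now take $\mathcal H=\ker\alpha$. The horizontal lift of $J\in T_\gamma\Gamma$ is a variation through unit-speed geodesics with normal variation field $J$. It changes $K$ to first order by $\kappa J$. Differentiating the Jacobi equation for $\zeta_t$ and pairing with $\zeta_t$ gives
$$dr(J)=-\zeta_t'(t+\pi+r)^{-2}\int_t^{t+\pi+r}\kappa J\zeta_t^2 .$$
By (2), this says
$$G=-R_+^2\,\mathcal G[F_\gamma],\qquad \mathcal G[F](s)=\int_s^{s+\pi}F(\sigma)\sin^2(\sigma-s)\,e^{i\sigma}d\sigma.\tag{5}$$

**Lemma 7.** *If $0\ne F\in\mathcal F$ and $E_2[F]\le0$, then $\mathcal G[F]$ is nowhere zero and has winding number $-1$.*

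*Proof.* Let $y=\sum_{n\text{ even}}F_ne^{ins}/d_n$. The integral $\int_0^\pi\sin^2\sigma\,e^{i(n+1)\sigma}d\sigma$ vanishes for odd $|n|\ge5$ and equals $-4i(n-3)/d_n$ for even $n$. Hence
$$\mathcal G[F]=4ie^{is}(3y+iy_s).\tag{6}$$

On real $\pi$-periodic $H^2$ functions, consider the form
$$\mathcal B(w)=\int_0^\pi\big(w_{ss}^2-10w_s^2+9w^2\big)\,ds=\pi\sum d_n|w_n|^2 .$$
It is positive definite on functions without the modes $\pm2$. The odd modes of $F$ contribute positively to $E_2$. Hence $y\neq0$ and $\mathcal B(y)\le0$.

We claim that a smooth $w\ne0$ with $\mathcal B(w)\le0$ has no double zero. Suppose, after a translation, that $w(0)=w_s(0)=0$. Let $n_1=|\sin s|^3$ and $n_2=\partial_sn_1$. Both lie in $H^2$, solve $Ln=0$ on $(0,\pi)$, and have double zeros at $0$ and $\pi$. Integration by parts shows that both are $\mathcal B$-orthogonal to $w$, $n_1$ and $n_2$.

Since $\int_0^\pi\sin^3s\cos2s\,ds=-\frac45\ne0$, some $\hat w=w-c_1n_1-c_2n_2$ has no modes $\pm2$. Then $\mathcal B(\hat w)=\mathcal B(w)\le0$, so $\hat w=0$. By smoothness, $Lw=0$ everywhere. A $\pi$-periodic solution of this equation is zero, which proves the claim.

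The component $y^{(2)}$ of $y$ in the modes $\pm2$ is nonzero. The claim applies to $y^{(2)}+\theta(y-y^{(2)})$ for all $0\le\theta\le1$. So $3y+iy_s$ has no zeros, and it has the winding number of $3\cos2s-2i\sin2s$, namely $-2$. Now use (6). ∎

Call $\gamma$ *exceptional* if $K\equiv1$ and $\kappa\equiv0$ along it.

**Corollary 8.** *If $E_1(\gamma)+E_2(\gamma)=0$ and $\gamma$ is not exceptional, then $\gamma$ has type I or type II.*

*Proof.* If $E_1<0$, use Lemma 6. If $E_2<0$, use Lemma 7 and (5). Otherwise both vanish, and at least one of the two lemmas applies. ∎

## 5. A topological obstruction

**Proposition 9.** *Let $N$ be the unit tangent bundle of an oriented Riemannian sphere $\Gamma$. Let $\mathcal H$ be any smooth plane field transverse to the fibers, and let $r\in C^\infty(N)$ be real with $r(s+\pi)=-r(s)$. Then some fiber has neither type I nor type II.*

*Proof.* Suppose that every fiber has one of the two types. Then every critical point of $r$ lies on a type I fiber, and $0$ is a regular value. Put $\Sigma=\{r=0\}$ and $W=\{r\ge0\}$.

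*Step 1: $\chi(W)\le1$.* Let $\iota$ be the involution $s\mapsto s+\pi$. A type I fiber exists because $r$ has a maximum. In the circle bundle $N/\iota$, this fiber meets the closed surface $\Sigma/\iota$ once, transversally. So some component of $\Sigma/\iota$ has nonzero mod 2 degree over $\Gamma$. A component $\Sigma_0$ of $\Sigma$ above it meets every fiber.

Each component $U$ of $N\setminus\Sigma$ contains an extremum of $r$. It therefore contains an arc of a type I fiber joining the two zeros of $r$ on that fiber. One of these zeros lies on $\Sigma_0$, so $U$ is adjacent to $\Sigma_0$.

It follows that $\{r>0\}$ and $\{r<0\}$ are connected. Since $H_1(N;\mathbb Q)=0$, the Mayer–Vietoris sequence shows that $\Sigma$ is connected. Thus $\chi(W)=\frac12\chi(\Sigma)\le1$.

*Step 2: $\chi(W)=4$.* Use $\mathcal H$ to split $TN=\mathbb R\partial_s\oplus\mathrm{pr}^*T\Gamma$. Consider any continuous nowhere-zero section $(P,G)$ of $\mathbb C\oplus\mathrm{pr}^*T\Gamma$. Let $\operatorname{ind}(P,G)$ be the total index of the vector field $(\operatorname{Im}P,-G)$ in the region $\{\operatorname{Re}P>0\}$. Zeros cannot cross $\{\operatorname{Re}P=0\}$, so this is a homotopy invariant.

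For the pair defined by $r$, the vector field is $-\nabla r$, which points out of $W$. By Poincaré–Hopf, $\operatorname{ind}(P,G)=\chi(W)$.

Take a partition of unity $a+b=1$ on $\Gamma$, subordinate to the open sets of type I and type II fibers. Deform $(P,G)$ linearly to $(aP,bG)$. On type I fibers $Pe^{-is}$ has a periodic logarithm, and on type II fibers so does $Ge^{is}$. Contract these logarithms to their fiber means. This operation does not depend on the branch or the basis. Through nowhere-zero pairs, we arrive at
$$(\Xi e^{is},\ \Theta e^{-is}),$$
where $\Xi$ and $\Theta$ are constant on fibers and have no common zero.

Rotating the basis by $\beta$ replaces $s$ by $s-\beta$ and $G$ by $e^{-i\beta}G$. It therefore replaces $\Theta$ by $e^{-2i\beta}\Theta$. So $\Theta$ is a section of the complex line bundle $T\Gamma^{\otimes2}$, which has degree $4$.

Perturb $\Theta$ slightly so that it is transverse to zero. Above each zero of $\Theta$ there is exactly one point with $\Xi e^{is}>0$. There $\partial_s\operatorname{Im}(\Xi e^{is})>0$, and the Jacobian of the vector field is block triangular. So the index of the vector field equals that of $\Theta$. These indices sum to $4$, contradicting Step 1. ∎

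## 6. Proofs of Theorems 1 and 2

*Proof of Theorem 2.* We have $E_1+E_2\equiv0$. Suppose that $K-1$ vanishes to infinite order along no geodesic. We modify $r$ and $\mathcal H$ near the exceptional geodesics so as to contradict Proposition 9.

Let $\gamma_0$ be exceptional. In Fermi coordinates,
$$K-1=a(t)y^m+O(y^{m+1}),\qquad m\ge2,\quad a\not\equiv0 .$$
Parametrize nearby geodesics $\gamma_z$ by small Jacobi fields $z\in T_{\gamma_0}\Gamma$, and choose the bases $j_1,j_2$ and the time origins smoothly. On $\gamma_z$ we have $y=z(t)+O(|z|^2)$. Hence, uniformly along $\gamma_z$,
$$K-1=O(|z|^m),\qquad F_{\gamma_z}=F^z+O(|z|^m),\qquad F^z:=mR^5a\,z^{m-1}.$$
Here $F^z$ is computed along $\gamma_0$. It is homogeneous of degree $m-1$ in $z$, and it lies in $\mathcal F$ by passage to the limit. It is nonzero for $z\ne0$, because Jacobi fields have isolated zeros.

Comparison of the Jacobi equation with $J''+J=0$ gives $r,r_s=O(|z|^m)$. It also shows that $e^{it}$ differs from a Jacobi field by $O(|z|^m)$. For any Jacobi field $J$, the function $J/R$ has mean zero in $s$. So in the notation of Lemma 6, $u_0=O(|z|^m)$. Therefore
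$$E_2(\gamma_z)=-E_1(\gamma_z)\le2\pi|u_0|^2=O(|z|^{2m}).$$
Divide by $|z|^{2m-2}$ and let $z\to0$ along a ray. This gives $E_2[F^z]\le0$ for all $z$.

Apply Lemma 7 to $F^z$ for $|z|=1$, and use (5) and compactness. On a small punctured disc about $\gamma_0$, all fibers have type II and
$$|G|\ge c|z|^{m-1}.$$
In particular, the exceptional geodesics are isolated. They form a closed set, so there are finitely many.

Near each one, use a cutoff to interpolate between $\mathcal H$ and the plane field $\{ds=0\}$, so that the latter is used on a smaller disc $D$. This changes $G$ by $O(|r_s|)=O(|z|^m)$, uniformly in the cutoff. If the discs are small enough, all fibers in them with $z\ne0$ keep type II.

Finally, replace $r$ by $r+\varepsilon\chi(z)\cos s$, where $\chi\in C_c^\infty(D)$ equals $1$ near $0$. This changes $G$ only above the compact set $\operatorname{supp}d\chi$, and there by $O(\varepsilon)$. For small $\varepsilon>0$, the fibers with $z\neq0$ still have type II. On the central fiber the new function is $\varepsilon\cos s$, which has type I.

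By Corollary 8, every fiber now has type I or II. This contradicts Proposition 9. ∎

*Proof of Theorem 1.* The round $S^2$ and $\mathbb{RP}^2$ have $m(\lambda)\asymp\sqrt\lambda$. Conversely, suppose that the upper limit is positive.

If the periodic points of the geodesic flow had measure zero, the Weyl remainder would be $o(\sqrt\lambda)$ by Duistermaat–Guillemin [DG], and so would $m(\lambda)$. So they have positive measure. By a countable covering, some local Poincaré return map fixes a set of positive measure. Being analytic, it is the identity. Its return time $T$ is constant because the flow preserves the contact form. The time-$T$ map is then the identity on an open set, hence everywhere.

The loops $\exp_x(tv)$, $0\le t\le T$, are all homotopic to each other, and so to their inverses. Thus all geodesics of the universal cover close at time $2T$. The cover is therefore compact, so it is an analytic Zoll sphere. Eigenfunctions lift, so we may work on the cover.

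Suppose that it is not round. Then $q$ is nonconstant by Theorem 2. By Proposition 5 and (3), $q\circ\mathrm{pr}$ is analytic on $N$. Hence $q_*\omega$ has no atoms, and the distribution functions in (S) converge uniformly. So the largest multiplicity in the $k$th cluster is $o(k)$. The clusters lie in $k(k+1)+O(1)$ and are eventually disjoint. Thus $m(\lambda)=o(\sqrt\lambda)$, a contradiction. ∎

## 7. Smooth metrics near the round one

Let $\Delta_0$ be the round Laplacian, with eigenvalues $\ell_k=k(k+1)$, projections $\Pi_k$ and spherical harmonics $Y_{km}$. For real $f$, define the second-order averaged operator
$$T_k(f)=\sum_{k'\ne k}\frac{\Pi_kf\,\Pi_{k'}f\,\Pi_k}{\ell_k-\ell_{k'}}.$$

**Lemma 10.** *There are $p\geq4$ and $C$ such that $\|T_k(f)\|\le Ck^{-2}\|f\|_{H^p}^2$ for all $k\ge1$.*

*Proof.* Let $Y\in\operatorname{ran}\Pi_k$ be a unit vector, and put $b_n=\|\Pi_{k+n}fY\|^2$. Partial fractions give
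$$\langle T_kY,Y\rangle=-\frac1{2k+1}\sum_{n\ne0}\frac{b_n}n+O(k^{-2}\|f\|_\infty^2).$$
Let $A=(\Delta_0+\frac14)^{1/2}$ and $f_t=e^{-itA}fe^{itA}$. Then $\langle[f_t,f]Y,Y\rangle=2i\sum b_n\sin nt$. By Egorov's theorem, $[f_t,f]$ has order $-1$ uniformly in $t\in[0,2\pi]$, with bounds involving finitely many derivatives of $f$. So this sum is $O(k^{-1}\|f\|_{H^p}^2)$ for some $p$. Integration against $\pi-t$ gives the same bound for $\sum_{n\neq0} b_n/n$. ∎

In polar coordinates, write $f=\sum_j\varphi_j(\theta)e^{ij\phi}$ and put $h_j=\int_0^\pi\varphi_j\,d\theta$.

**Lemma 11.** *If $f$ is smooth, real and odd under the antipodal map, then for $m\ge1$,*
$$\sum_{k\ge m}\langle T_k(f)Y_{km},Y_{km}\rangle=-\frac14\sum_{j>2m}|h_j|^2 .$$

*Proof.* By Lemma 10 we may assume that $f$ is a polynomial. Write $Y_{km}=u_k^{|m|}(\theta)e^{im\phi}/\sqrt{2\pi\sin\theta}$. The functions $u_k^a$, $k\ge a$, are the orthonormal eigenfunctions of
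$$H_a=-\partial_\theta^2+\big(a^2-\tfrac14\big)\sin^{-2}\theta$$
on $(0,\pi)$, with eigenvalues $z_k=(k+\frac12)^2$.

The mode $\varphi=\varphi_j$ contributes $B(m,|m+j|)$ to the left side, where
$$B(a,b)=\sum_{k\ge a}\ \sum_{k'\ge b,\ k'\ne k}\frac{\big|\int\varphi\,u_k^au_{k'}^b\big|^2}{z_k-z_{k'}}.$$
For these $a,b$, oddness of $f$ gives $\int\varphi u_k^au_k^b=0$. We claim that
$$B(a,b)=\tfrac18\operatorname{sgn}(a-b)\,\Big|\int_0^\pi\varphi\Big|^2.\tag{7}$$
Summing (7) over $j$ proves the lemma, since $|h_{-j}|=|h_j|$ and $h_j=0$ for even $j$.

The summands are $O(1/k)$ and vanish when $|k-k'|>\deg f$. We may therefore exchange the sums, which gives $B(a,b)=-B(b,a)$. It remains to treat $a<b$. By separating real and imaginary parts, we may take $\varphi$ real.

Let $v_a$ be the solution of $H_av=zv$ that is regular at $0$. Put $w_a(\theta)=v_a(\pi-\theta)$ and $D_a=w_a\partial_\theta v_a-v_a\partial_\theta w_a$. The resolvent kernel of $H_b$ is $g_b(\theta,\vartheta)=v_b(\min)\,w_b(\max)/D_b$, where the minimum and maximum are those of $\theta,\vartheta$. Define
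$$\Phi(z)=\iint\frac{v_a(\theta)w_a(\vartheta)}{D_a}\,g_b(\theta,\vartheta)\,\varphi(\theta)\varphi(\vartheta)\,d\theta\,d\vartheta .$$
This is meromorphic and does not depend on the normalization of $v_a$ or $v_b$. Convergence at the endpoints follows from $a<b$, as in the bounds below.

At $z_k$, $k\ge a$, the first factor has residue $-u_k^a\otimes u_k^a$. The polar part of $g_b$ contributes no residue, because $\int\varphi u_k^bv_a$ and $\int\varphi u_k^bw_a$ both vanish at $z_k$. So the residue of $\Phi$ at $z_k$ is the $k$th inner sum in $B(a,b)$.

Let $z=\mu^2$, with $\operatorname{Re}\mu\ge0$ and $|\mu|=n$ a large integer. We use the standard large-degree estimates for Legendre functions, obtained by comparison with Bessel's equation at each endpoint (see [O, Ch. 12]). With a suitable normalization, on compact subintervals,
$$v_a=\cos\big(\mu\theta-\tfrac{a\pi}2-\tfrac\pi4\big)+O\big(n^{-1}e^{|\operatorname{Im}\mu|\theta}\big),\qquad D_a=(-1)^a\mu\cos(\pi\mu)\,(1+o(1)).$$
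On the whole interval,
$$|v_a(\theta)|\le Ce^{|\operatorname{Im}\mu|\theta}\beta(\theta)^a,\qquad \beta(\theta)=\frac{\min(1,n\theta)}{\min(1,n(\pi-\theta))}.$$

The function $\beta$ is nondecreasing, and $|\cos\pi\mu|\ge ce^{\pi|\operatorname{Im}\mu|}$ on these circles. Hence the kernel $z\,v_a(\theta)w_a(\vartheta)g_b/D_a$ is bounded by
$$Ce^{-2|\operatorname{Im}\mu|(\vartheta-\theta)}\quad(\theta<\vartheta),\qquad C\big(\beta(\vartheta)/\beta(\theta)\big)^{b-a}\le C\quad(\theta>\vartheta).$$
For fixed $\arg z\ne0$, it tends to $0$ in the first region and to $-\frac14$ in the second. By dominated convergence,
$$\frac1{2\pi i}\oint_{|z|=n^2}\Phi\,dz\longrightarrow-\frac18\Big(\int_0^\pi\varphi\Big)^2 .$$
This proves (7). ∎

*Proof of Theorem 3.* By uniformization and scaling, a metric $C^\infty$-close to the round metric $g_0$ can be written $(1+f)g_0$, with $f$ small in $C^\infty$ and $\Pi_0f=0$. By the implicit function theorem, a Möbius map near the identity also arranges $\Pi_1f=0$.

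Put $\varepsilon=\|f\|_{H^p}$. Assume that $\varepsilon>0$ is small and $\|f\|_{H^{100p+99}}\le1$. Let $f_e,f_o$ be the even and odd parts of $f$. By interpolation, each satisfies
$$\|f_\bullet\|_{H^p}\le\|f_\bullet\|_{H^{-1}}^{0.99}.\tag{8}$$

*Step 1: reduction to a cluster.* Suppose that the metric is maximally degenerate. Its $k$th distinct eigenvalue is $\lambda=\ell_k(1+O(\varepsilon))$, by min–max. The operator $\Delta_0-\lambda-\lambda f$ has a kernel of dimension $2k+1$.

Let $1\le k\le\Lambda:=\varepsilon^{-2/3}$. The compression of this operator to $\ker\Pi_k$ is invertible, with inverse $(\Delta_0-\ell_k)^{-1}+O(\varepsilon)$. Its Schur complement on $\operatorname{ran}\Pi_k$ has a kernel of full dimension, so it vanishes. Dividing by $\lambda^2$ gives
$$T_k(f)-\lambda^{-1}\Pi_kf\,\Pi_k=c_k\Pi_k+O(\varepsilon^3),\tag{9}$$
with scalars $c_k$ and an error uniform in $k$.

*Step 2: the even part.* Since $\Pi_0f=0$, the operator $\Pi_kf\Pi_k$ has trace zero. So (9) and Lemma 10 give $\|\Pi_kf\Pi_k\|=O(\varepsilon^2+k^2\varepsilon^3)$.

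In any polar coordinates, $\langle fY_{kk},Y_{kk}\rangle$ differs from the equatorial mean of $f$ by $O(\varepsilon/k)$. Taking $k\approx\varepsilon^{-1/2}$ shows that all great-circle means of $f$ are $O(\varepsilon^{3/2})$. The Funk transform has multipliers of size $l^{-1/2}$ in even degree $l$. Hence $\|f_e\|_{H^{-1}}=O(\varepsilon^{3/2})$, and (8) gives
$$\|f_e\|_{H^p}=O(\varepsilon^{1.48}).$$

*Step 3: the odd part.* By parity, $T_k(f)=T_k(f_o)+T_k(f_e)$ and $\Pi_kf\Pi_k=\Pi_kf_e\Pi_k$. So (9) becomes
$$T_k(f_o)-\ell_k^{-1}\Pi_kf_e\Pi_k=c_k\Pi_k+O(\varepsilon^3+\varepsilon^{2.4}k^{-2}).$$
Pair this with $Y_{km}$ for $m=1,2$, and sum over $m\le k\le\Lambda$. The errors add up to $O(\varepsilon^{7/3})$. Extending the sum on the left to infinity costs $O(\varepsilon^{1.48}/\Lambda)=O(\varepsilon^{2.1})$.

The $f_e$ term then disappears, because $f_e$ has mean zero and
$$\sum_{k\ge m}\frac{|Y_{km}|^2}{\ell_k}=\frac1{4\pi m}.$$
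This identity underlies Engman's trace formula [E]. It holds because the Green function of the $m$th angular mode is $e^{-m|x-x'|}/2m$ in the Mercator coordinate $x$.

Apply Lemma 11 to $f_o$ and subtract the cases $m=1$ and $m=2$. We obtain
$$|h_3|^2=c+O(\varepsilon^{2.1}),$$
where $c$ and the error bound do not depend on the choice of polar coordinates.

As the coordinate frame varies over $SO(3)$, a rotation by $\beta$ about the polar axis multiplies $h_3$ by $e^{3i\beta}$. So $h_3$ is a section of a line bundle of degree $\pm6$ over $S^2$, and it has a zero. Therefore $c=O(\varepsilon^{2.1})$ and $\sup|h_3|=O(\varepsilon^{1.05})$.

For odd $l\ge3$, the associated Legendre function satisfies, up to sign,
$$\int_0^\pi P_l^3(\cos\theta)\,d\theta=\int_{-1}^1(1-x^2)\,\partial_x^3P_l\,dx=2(l-1)(l+2).$$
Schur orthogonality, with normalized Haar measure, now gives
$$\|h_3\|_{L^2(SO(3))}^2=\frac1\pi\sum_{l\ge3\text{ odd}}\frac{(l-3)!}{(l+3)!}(l-1)^2(l+2)^2\,\|\Pi_lf\|^2\asymp\|f_o\|_{H^{-1}}^2 .$$
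The last comparison uses $\Pi_1f=0$. By (8), $\|f_o\|_{H^p}=O(\varepsilon^{1.03})$.

Together with Step 2 this gives $\varepsilon\le C\varepsilon^{1.03}$, which is false for small $\varepsilon>0$. Hence $f=0$. ∎

In a continuous family of maximally degenerate metrics, the members of constant curvature form a closed set, and by Theorem 3 also an open one. So the round sphere has no nontrivial smooth deformation that preserves its multiplicities.
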